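\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{problem}{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Ric}{Ric}

\title[Minimal spheres with unbounded Morse index]{Existence of minimal spheres with unbounded Morse index for an open set of metrics}
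\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed three-manifold carries a $C^3$-open and $C^0$-dense set of metrics that admit embedded minimal two-spheres of arbitrarily large Morse index. The set contains metrics of positive scalar curvature whenever the manifold does. This answers negatively, on $S^3$ and on every other closed three-manifold, the question of whether the genus bounds the index for a generic metric. The proof rests on the multiplicity one theorem of Wang--Zhou, applied to relative families of spheres with many sheets.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The program of Pitts--Rubinstein \cite{PR87} for studying three-manifolds through minimal surfaces calls for a bound on the Morse index in terms of the genus. It led to the following question, which is discussed by Colding--Minicozzi \cite{CM00}, Colding--Hingston \cite{CH03} and Colding--De Lellis \cite{CD05}.

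\begin{problem}
Let $M$ be a closed three-manifold, for instance $S^3$. For a generic metric on $M$, is the Morse index of the closed embedded minimal surfaces of a fixed genus bounded? Is this true at least for a generic metric of positive scalar curvature?
\end{problem}

We show that the answer is negative on every closed three-manifold, already in genus zero. All metrics in this paper are smooth, and ``generic'' is meant in the sense of Baire, so one nonempty open set of counterexamples settles the question. The following is our main result; it is proved in Section \ref{ss:open}.

\begin{thmx}\label{thm:A}
Let $M$ be a closed three-manifold. There is a set $\U$ of metrics on $M$, open in the $C^3$ topology and dense in the $C^0$ topology, such that each $g\in\U$ admits embedded minimal two-spheres $\Gamma_k$ with
\[
\Area(\Gamma_k)\to\infty\qquad\text{and}\qquad \operatorname{index}(\Gamma_k)\to\infty .
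\]
If $M$ admits a metric of positive scalar curvature, then $\U$ contains such a metric.
\end{thmx}

When the Ricci curvature is positive, the compactness theorem of Choi--Schoen \cite{CS85} bounds both area and index in terms of the genus. Colding--Minicozzi \cite{CM00} and Dean \cite{Dea03} found open sets of metrics for which the area bound fails, but their surfaces are stable. Examples with unbounded index were given by Hass--Norbury--Rubinstein \cite{HNR03} on $S^3$, by Colding--Hingston \cite{CH03} on every three-manifold, and by Colding--De Lellis \cite{CD05} in every genus and with positive scalar curvature. These constructions use special metrics and leave the generic case open. The closest earlier result is the recent preprint \cite{RP26}. It finds an open set of metrics of positive scalar curvature on $\mathbb{RP}^3$, without stable minimal spheres, whose lifts contain antipodally invariant minimal spheres of arbitrarily large index. The lifted metrics have an involution, so they form a nowhere dense set of metrics on $S^3$. Theorem \ref{thm:A} requires no symmetry and no assumption on $M$.

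The spheres in Theorem \ref{thm:A} lie in a nearly cylindrical neck, and the area of $\Gamma_k$ is about $k$ times that of a cross-section. There are two obstacles to finding them by the min-max theory of Simon--Smith \cite{Smi82,CD03}. First, by Hatcher's theorem \cite{Hat83} the space of embedded spheres in $S^3$ has the homotopy type of $\mathbb{RP}^3$, so it has no homology in high degrees. Second, a family of spheres with $k$ sheets might only detect a minimal cross-section with multiplicity $k$. We overcome the first obstacle with relative classes. For the second we use the central idea of the work of Wang--Zhou \cite{WZ23} on Yau's four spheres problem: an unstable min-max component has multiplicity one, and the stable ones can be pushed to infinity along the cylindrical ends of Song \cite{Son23}.

The outcome is a local theorem. Fix a metric $\gamma_0$ of positive curvature on $S^2$ and a number $\ell>0$. A metric on $S^2\times[-4\ell,4\ell]$ that is $C^3$-close to the product has a canonical foliation by spheres $\Sigma_t$ of constant mean curvature (Lemma \ref{lem:cmc}). Write $a(t)=\Area(\Sigma_t)$.

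\begin{thmx}\label{thm:B}
There is $\varepsilon_0=\varepsilon_0(\gamma_0,\ell)>0$ with the following property. Let $g$ be a metric on $S^2\times[-4\ell,4\ell]$ with $\|g-(\gamma_0+dz^2)\|_{C^3}<\varepsilon_0$. Suppose that $t_1<t_*<t_2$ are critical points of $a$ in $[-2\ell,2\ell]$, with $a'>0$ on $(t_1,t_*)$ and $a'<0$ on $(t_*,t_2)$. Put $A=\max\{a(t_1),a(t_2)\}$. Then for infinitely many $k$ there is an embedded minimal two-sphere $\Gamma_k$ strictly between $\Sigma_{t_1}$ and $\Sigma_{t_2}$ with
\[
|\Area(\Gamma_k)-kA|\le A/4,
\]
and $\operatorname{index}(\Gamma_k)\to\infty$. If $\Sigma_{t_*}$ is unstable, then $\Gamma_k$ exists for every $k\ge2$.
\end{thmx}

No nondegeneracy is assumed in Theorem \ref{thm:B}. It therefore has a consequence for all metrics in a neighborhood of a product, generic or not.

\begin{thmx}\label{thm:C}
Every metric on $S^2\times(\R/\ell\Z)$ that is sufficiently $C^3$-close to $\gamma_0+dz^2$ admits infinitely many embedded minimal two-spheres.
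\end{thmx}

\begin{remark}
On $S^3$, the closure of $\U$ in the smooth topology meets the closure of the set of metrics with positive sectional curvature (Remark \ref{rem:sharp}). Thus the counterexamples come arbitrarily close to the range of the Choi--Schoen theorem. We treat only genus zero, and we make no claim about a fixed positive genus.
\end{remark}

The multiplicity one theorem of \cite{WZ23} builds on the prescribed mean curvature approximation of Zhou \cite{Zho20} and on the regularity theory of Sarnataro--Stryker \cite{SS23}. So far it has mainly been used to find a definite finite number of minimal surfaces of a given genus; see \cite{WZ23,WZ26} for spheres and \cite{CL24} for tori. Here it produces infinitely many of the same genus.

\subsection{Sketch of the proof}
Let $N$ be the region between $\Sigma_{t_1}$ and $\Sigma_{t_2}$. Following \cite{Son23,WZ23}, we attach a long, slightly tapered cylinder to each boundary component of $N$. We then cap off the ends to obtain a metric on $S^3$. The argument has three parts.
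\begin{itemize}
\item Minimal surfaces of bounded area in this $S^3$ lie in the interior of $N$, and any two of them intersect. The only one that can be stable is $\Sigma_{t_*}$.
\item To a polynomial of degree at most $k$ we attach one smooth embedded sphere, with a sheet near each real root and thin tubes joining consecutive sheets. These spheres form a $k$-disk, and on its boundary there are at most $k-1$ sheets.
\item The Borsuk--Ulam theorem shows that the width of this disk, relative to its boundary, is almost $kA$ or more. The spheres on the boundary have area at most $(k-1)A+A/4$, so the width exceeds the boundary values.
\end{itemize}

The main point is that the error $A/4$ does not depend on $k$. A sheet inside $N$ can have area as large as $A+\eta$, where $\eta=a(t_*)-A$, and the total excess $k\eta$ would ruin the estimate for large $k$. We remove two small polar caps from every sheet in $N$. This saves $\eta$ on each sheet. The tubes that replace the caps occupy disjoint ranges of heights, so together they cost only $O(\sqrt\eta)$.

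Families indexed by polynomials go back to Gromov and Guth, and they are used for cycles in \cite{MN17,Son23}. Saving area by opening a tube between sheets is the idea behind the catenoid estimate \cite{KMN20,HK19}. The shape of our spheres is modeled on the rotationally symmetric examples of \cite{HNR03,CD05}.

\subsection{Outline of the paper}
Section \ref{sec:prelim} recalls the results we use and describes the geometry of a neck. In Section \ref{sec:cyl} we construct the metrics on $S^3$ and confine their minimal surfaces. Section \ref{sec:width} contains the families of spheres and the width estimates. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Section \ref{sec:existence}.

\section{Preliminaries}\label{sec:prelim}

In this section we state the two main external results, and then construct the foliation of a neck and classify its stable minimal surfaces.

\subsection*{Notations}
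\begin{itemize}
\item $S^2$ is the unit sphere in $\R^3$. We write $y\in[-1,1]$ for the first Cartesian coordinate and $\vartheta$ for the angle around the $y$-axis. The round area form is $dy\,d\vartheta$.
\item $\gamma_0$ and $\ell$ are fixed as in the introduction. An \emph{$\varepsilon$-neck} is a metric $g$ on $S^2\times[-4\ell,4\ell]$ with $\|g-(\gamma_0+dz^2)\|_{C^3}<\varepsilon$.
\item $\E$ is the space of pairs $(\Sigma,\Omega)$, where $\Sigma\subset S^3$ is a smoothly embedded two-sphere and $\Omega$ is one of the two regions it bounds, with the smooth topology.
\item Closed minimal surfaces are smooth and embedded. Those we consider lie in $S^3$ or in $S^2\times\R$, so they are orientable and two-sided.
\end{itemize}

\subsection{Relative min-max and multiplicity one}
Let $X$ be a finite cubical complex, $Z\subset X$ a subcomplex, and $\Phi_0:X\to\E$ a continuous map. Let $\Pi$ be the set of maps homotopic to $\Phi_0$ relative to $Z$. For a metric on $S^3$, the width of $\Pi$ is
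\[
\mathbf L(\Pi)=\inf_{\Phi\in\Pi}\max_{x\in X}\Area(\Phi(x)).
\]
We need the following special case of \cite[Theorem 7.2]{WZ23}. It holds for every smooth metric.

\begin{theorem}[Wang--Zhou]\label{thm:WZ}
Suppose that $\mathbf L(\Pi)>\max_{x\in Z}\Area(\Phi_0(x))$. Then there are pairwise disjoint embedded minimal two-spheres $S_1,\dots,S_q$ and positive integers $m_1,\dots,m_q$ such that
\[
\mathbf L(\Pi)=\sum_{i=1}^q m_i\Area(S_i),
\]
and $m_i=1$ whenever $S_i$ is unstable.
\end{theorem}

To pass from area to index we use \cite[Theorem 1.3]{CKM17}.

\begin{theorem}[Chodosh--Ketover--Maximo]\label{thm:CKM}
In a closed three-manifold of positive scalar curvature, for each $I$ there is an upper bound on the area of the connected closed embedded minimal surfaces of index at most $I$.
\end{theorem}

\subsection{The foliation of a neck}
Fix $\alpha\in(0,1)$.

\begin{lemma}\label{lem:cmc}
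Let $g$ be an $\varepsilon$-neck with $\varepsilon$ small. For each $t\in[-3\ell,3\ell]$ there is a unique function $w_t$ on $S^2$, with zero $\gamma_0$-mean and lying in a fixed small ball of $C^{2,\alpha}$, whose graph $\Sigma_t=\{z=t+w_t\}$ has constant mean curvature $H(t)$. The $\Sigma_t$ form a smooth foliation, and $H\in C^1([-3\ell,3\ell])$ depends continuously on $g$ in the $C^3$ topology. In coordinates $(x,t)$ that follow the normal trajectories of the foliation,
\begin{equation}\label{eq:metric}
g=u(x,t)^2dt^2+\gamma_t ,
\end{equation}
where $u\to1$ and $\gamma_t\to\gamma_0$ uniformly as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
Consider the map that sends $(w,c)$ to the mean curvature of the graph of $t+w$, minus $c$. For the product metric its linearization at $(0,0)$ is $(w,c)\mapsto-\Delta w-c$. This is an isomorphism onto $C^{0,\alpha}(S^2)$ when $w$ ranges over $C^{2,\alpha}$ functions of zero mean. The implicit function theorem gives $w_t$ and $H(t)$, their uniqueness, and their dependence on $t$ and $g$. It also shows that $w_t$ and $\partial_tw_t$ tend to $0$ in $C^{2,\alpha}$ as $\varepsilon\to0$. Hence the graphs foliate, and they are smooth by elliptic regularity. Finally, the flow of $\nabla t/|\nabla t|^2$ identifies the leaves by maps that are $C^1$-close to the identity of $S^2$, which gives \eqref{eq:metric}.
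\end{proof}

We choose the sign of $H$ so that the area form $dv_t$ of $\gamma_t$ satisfies $\partial_t\,dv_t=uH\,dv_t$. Then $a'(t)=H(t)\int u\,dv_t$, so the minimal leaves correspond to the critical points of $a$.

\begin{lemma}\label{lem:stable}
If $\varepsilon$ is small, then every connected closed stable minimal surface of an $\varepsilon$-neck that lies between $\Sigma_{-2\ell}$ and $\Sigma_{2\ell}$ is a leaf.
\end{lemma}

\begin{proof}
Let $S_i$ be such a surface for an $\varepsilon_i$-neck, where $\varepsilon_i\to0$. The $S_i$ stay away from the boundary of the neck, so their curvatures are uniformly bounded \cite{Sch83}. For any $p_i\in S_i$, a subsequence of the pointed surfaces $(S_i,p_i)$ converges to a complete two-sided stable minimal immersion into $(S^2\times\R,\gamma_0+dz^2)$. This manifold has $\Ric\ge0$, so the unit normal of the limit satisfies $\Ric(\nu,\nu)=0$ by \cite{FS80,SY82}. Since $\gamma_0$ has positive curvature, $\nu$ is vertical.

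It follows that the tangent planes of $S_i$ become uniformly horizontal. Then the projection $S_i\to S^2$ is a covering, hence a diffeomorphism, and $S_i$ is the graph of a function whose gradient tends to zero. By Schauder estimates, this function minus its mean tends to zero in $C^{2,\alpha}$. The uniqueness in Lemma \ref{lem:cmc} shows that $S_i$ is a leaf for large $i$.
\end{proof}

\section{Cylindrical ends and confinement}\label{sec:cyl}

In this section and the next, $g$ is an $\varepsilon$-neck with $\varepsilon$ small, and $t_1<t_*<t_2$ are as in Theorem \ref{thm:B}. Reversing $t$ if necessary, we assume that $A=a(t_1)\ge a(t_2)$. We put
\[
\Sigma_*=\Sigma_{t_*},\qquad \eta=a(t_*)-A>0 .
\]
As $\varepsilon\to0$ we have $\eta\to0$ and $A\to\Area(S^2,\gamma_0)$. We now embed most of the region $\{t_1<t<t_2\}$ in a three-sphere with long ends, and show that minimal surfaces of bounded area do not enter the ends.

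\subsection{Construction of the metrics}
For large $j$, choose smooth functions $\varphi_j:\R\to(t_1,t_2)$ such that
\begin{itemize}
\item $0<\varphi_j'\le1$, and $\varphi_j(s)=s$ for $s\in[t_1+1/j,\,t_2-1/j]$;
\item as $j\to\infty$, $\varphi_j$ converges uniformly, with all derivatives, to $t_1$ on $(-\infty,t_1-1]$ and to $t_2$ on $[t_2+1,\infty)$.
\end{itemize}
On $S^2\times[-j,j]$ define
\begin{equation}\label{eq:gj}
g_j=U^2ds^2+\hat\gamma_s,\qquad U(x,s)=u(x,\varphi_j(s)),\qquad \hat\gamma_s=\gamma_{\varphi_j(s)} .
\end{equation}
This agrees with $g$ on $S^2\times[t_1+1/j,t_2-1/j]$. Let $h$ be the logarithmic $s$-derivative of the area form of $\hat\gamma_s$. Then
\begin{equation}\label{eq:h}
h(x,s)=\varphi_j'(s)\,u(x,\varphi_j(s))\,H(\varphi_j(s)),
\end{equation}
and therefore
\begin{equation}\label{eq:sign}
h>0\ \text{ for } s<t_*,\qquad h<0\ \text{ for } s>t_* .
\end{equation}

We extend $g_j$ to a metric of the same form $U^2ds^2+\hat\gamma_s$ on some $S^2\times(s_-,s_+)$, so that \eqref{eq:sign} still holds, and so that near $s_\pm$ we have $U=1$ and $\hat\gamma_s$ is $|s-s_\pm|^2$ times the round metric. To do this at the lower end, continue \eqref{eq:gj} for one more unit of length while multiplying $\hat\gamma_s$ by a function of $s$ whose logarithmic derivative goes from zero to a large positive value. Over the next unit, keep this derivative large and deform $U$ to $1$ and the slice metric to a round one. Then close up with a Euclidean ball. The upper end is treated in the same way. Adding the two poles gives a smooth metric $g_j$ on $S^3$.

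\begin{lemma}\label{lem:meet}
Every connected closed minimal surface in $(S^3,g_j)$ meets $\Sigma_*$.
\end{lemma}

\begin{proof}
Otherwise it lies in $\{s<t_*\}$ or in $\{s>t_*\}$. In the first case, at a maximum of $s$ it touches from inside the boundary of a region $\{s\le s_0\}$, which is strictly mean convex by \eqref{eq:sign}. This contradicts the maximum principle. The second case is symmetric.
\end{proof}

\subsection{Confinement}
The next result is a version of Song's confinement theorem \cite{Son23}. We give a direct proof for the metrics $g_j$.

\begin{proposition}\label{prop:confine}
For every $\Lambda>0$ there is $\delta>0$ such that, for all large $j$, every connected closed minimal surface in $(S^3,g_j)$ of area at most $\Lambda$ lies in $\{t_1+\delta\le s\le t_2-\delta\}$.
\end{proposition}

\begin{proof}
The two ends are handled by the same argument. So suppose that, along a subsequence, there are such surfaces $S_j$ with $\min_{S_j}s\le t_1+o(1)$. By Lemma \ref{lem:meet}, $S_j$ also meets $\{s=t_*\}$. In this proof constants may depend on $g$ and $\Lambda$, but not on $j$ or on the parameter $\sigma$ below.

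\medskip
\noindent\emph{Step 1: $S_j\subset\{s>-j\}$ for large $j$.}

The metrics $g_j$ have uniformly bounded geometry on $S^2\times[-j,t_1-1]$. If the connected surface $S_j$ crossed this region, the monotonicity formula would give $\Area(S_j)\ge cj$, which is false for large $j$.

\medskip
\noindent\emph{Step 2: A tilt estimate near $\Sigma_{t_1}$.}

Let $n=U^{-1}\partial_s$. For a two-plane with unit normal $\nu$, put $\theta^2=1-\langle n,\nu\rangle^2$. We claim that for $0<\sigma<(t_*-t_1)/2$ and all large $j$,
\begin{equation}\label{eq:tilt}
\int_{S_j\cap\{\sigma<s-t_1<2\sigma\}}\theta^2\le C\sigma^2 .
\end{equation}
The Lie derivative $B=\mathcal L_{\partial_s}g_j=\partial_s(U^2)\,ds^2+\partial_s\hat\gamma_s$ has no mixed terms, and $|B|\le C\varphi_j'$ on $S^2\times[-j,j]$. Write $\nu=\langle n,\nu\rangle n+\theta e$ with $e$ a horizontal unit vector. Then
\[
\dv_{S_j}\partial_s=\tfrac12\big(\tr B-B(\nu,\nu)\big)=h+\tfrac12\theta^2\big(B(n,n)-B(e,e)\big)\le h+K\varphi_j'\theta^2
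\]
for some constant $K$. Also $\langle\nabla^{S_j}s,\partial_s\rangle=\theta^2$. Let $\chi(s)$ equal $1$ for $s\le t_1+\sigma$, vanish for $s\ge t_1+2\sigma$, and be linear in between. We obtain
\[
\dv_{S_j}\big(\chi e^{-K\varphi_j}\partial_s\big)\le e^{-K\varphi_j}\big(\chi'\theta^2+\chi h\big).
\]
The left side integrates to zero, because $S_j$ is closed, minimal, and contained in $\{s>-j\}$. Since $H(t_1)=0$, formula \eqref{eq:h} gives $|h|\le C\sigma$ on $\{-j\le s\le t_1+2\sigma\}$ once $1/j<\sigma$. As $e^{-K\varphi_j}$ is bounded above and below, \eqref{eq:tilt} follows.

\medskip
\noindent\emph{Step 3: The limit is stationary across $\Sigma_{t_1}$.}

On each compact subset of $N^\circ=S^2\times(t_1,t_2)$ we have $g_j=g$ for large $j$. By Allard's compactness theorem \cite{Sim83}, a subsequence of $S_j\cap N^\circ$ converges in $N^\circ$ to a $g$-stationary integral varifold $V$ of mass at most $\Lambda$. The estimate \eqref{eq:tilt} holds for $V$. We extend $V$ by zero to the open set $O=S^2\times(-3\ell,t_*)$ of the original neck. In particular,
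\begin{equation}\label{eq:nomass}
\|V\|(\Sigma_{t_1})=0 .
\end{equation}

Let $Y$ be a smooth vector field with compact support in $O$, and let $T_\sigma=\{\sigma<t-t_1<2\sigma\}$. The field $(1-\chi(t))Y$ has compact support in $N^\circ$. The first variation formula and the Cauchy--Schwarz inequality give
\[
\Big|\int(1-\chi)\dv Y\,dV\Big|\le\frac{C_Y}{\sigma}\int_{T_\sigma}\theta\,dV\le C_Y\,\|V\|(T_\sigma)^{1/2}.
\]
The right side tends to zero with $\sigma$, because $V$ has finite mass. Hence $V$ is stationary in $O$.

\medskip
\noindent\emph{Step 4: Conclusion.}

For each $t\in(t_1,t_*)$, the connected surface $S_j$ meets $\Sigma_t$ when $j$ is large. By the monotonicity formula, $\spt\|V\|$ meets $\Sigma_t$ too. So in $O$ the support of $V$ lies on one side of the minimal surface $\Sigma_{t_1}$ and touches it. By the strong maximum principle for stationary varifolds \cite{SW89,Whi10}, it contains $\Sigma_{t_1}$. A stationary integral varifold has density at least one at every point of its support, so $\|V\|(\Sigma_{t_1})\ge a(t_1)>0$. This contradicts \eqref{eq:nomass}.
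\end{proof}

\subsection{The Frankel property}

\begin{proposition}\label{prop:frankel}
Given $\Lambda$, the following hold for all large $j$. Let $S$ and $S'$ be connected closed minimal surfaces in $(S^3,g_j)$ of area at most $\Lambda$. Then
\begin{enumerate}
\item $S$ lies in the open region of $N^\circ$ where $g_j=g$;
\item either $S=\Sigma_*$ or $S$ is unstable;
\item $S\cap S'\ne\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (1) is Proposition \ref{prop:confine} with $1/j<\delta$. If $S$ is stable, it is a leaf by (1) and Lemma \ref{lem:stable}. The only minimal leaf in $N^\circ$ is $\Sigma_*$, which proves (2).

Suppose that $S$ and $S'$ are disjoint. By Lemma \ref{lem:meet} neither equals $\Sigma_*$, so both are unstable. They bound a region between them. Push both into this region by small multiples of their first eigenfunctions. This gives a compact region $R$, disjoint from $S$, with two strictly mean convex boundary components of area less than $\Lambda$. Either component is nontrivial in $H_2(R;\Z_2)$. Minimizing area in its class gives a closed stable minimal surface in $R$ of area at most $\Lambda$. By (2) this surface is $\Sigma_*$. Then $\Sigma_*$ is disjoint from $S$, contrary to Lemma \ref{lem:meet}.
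\end{proof}

\section{Sweepouts and width estimates}\label{sec:width}

In this section we fix an integer $k\ge2$. We construct a $k$-parameter family of spheres in $(S^3,g_j)$ and locate its relative width up to an error of $A/4$. The smallness required of $\varepsilon$ will not depend on $k$.

\subsection{Spheres with many sheets}
Let $f:(s_-,s_+)\to(-1,1)$ be smooth with compact support. Define
\[
\Sigma_f=\{y=f(s)\}\cup\{\text{the two poles}\},\qquad \Omega_f=\{y<f(s)\}.
\]
The set $\Sigma_f$ meets each slice in one circle, and it is a flat disk near each pole. So it is a smoothly embedded sphere, and $(\Sigma_f,\Omega_f)\in\E$. Each time $f$ passes quickly between values near $-1$ and values near $1$, the sphere has a sheet close to a slice.

Write the area form of $\hat\gamma_s$ as $J\,dy\,d\vartheta$, and put $\rho(s,y)=\int_0^{2\pi}J\,d\vartheta$. In the parameters $(s,\vartheta)$, the area element of $\Sigma_f$ is $|(\partial_s+f'\partial_y)\wedge\partial_\vartheta|\le U|\partial_\vartheta|+|f'|J$. Hence
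\begin{equation}\label{eq:area}
\Area(\Sigma_f)\le\int_{s_-}^{s_+}\!\!\int_0^{2\pi}U|\partial_\vartheta|\,d\vartheta\,ds+\int_{s_-}^{s_+}|f'(s)|\,\rho(s,f(s))\,ds,
\end{equation}
where the first integrand is evaluated at $y=f(s)$. By Lemma \ref{lem:cmc} there is a constant $C_0$, depending only on $\gamma_0$, such that on $S^2\times[-j,j]$
\begin{equation}\label{eq:C0}
\tfrac12\le U\le2,\qquad C_0^{-1}\le J\le C_0,\qquad|\partial_\vartheta|\le C_0\sqrt{1-y^2}.
\end{equation}

Put $r=C_0\eta/(4\pi)$, which is less than $1$ when $\varepsilon$ is small. For a small $\varrho>0$, choose a smooth compactly supported function $\beta:(s_-,s_+)\to[0,1]$ such that
\begin{itemize}
\item $\beta=1-r$ on $[t_1,t_2]$;
\item $\beta=1$ on $[s_-+\varrho,t_1-1]$ and on $[t_2+1,s_+-\varrho]$;
\item $\beta$ is monotone on each of the four remaining intervals.
\end{itemize}
Let $\mathcal P_d$ be the unit sphere in the space of real polynomials of degree at most $d$, for the Euclidean norm on the coefficients. For $T>0$ and $P\in\mathcal P_k$, define
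\[
f_P(s)=\beta(s)\tanh\big(TP(s)\big),\qquad \Phi_0(P)=(\Sigma_{f_P},\Omega_{f_P}).
\]
The map $\Phi_0:\mathcal P_k\to\E$ is continuous. Let $X\subset\mathcal P_k$ be the closed hemisphere on which the coefficient of $s^k$ is nonnegative, and let $Z=\partial X=\mathcal P_{k-1}$. The pair $(X,Z)$ is homeomorphic to a $k$-cube and its boundary. Let $\Pi_k$ be the homotopy class of $\Phi_0|_X$ relative to $Z$.

\subsection{Upper bound}

\begin{proposition}\label{prop:upper}
Suppose that $\varepsilon$ is small, depending only on $\gamma_0$ and $\ell$. Then for all large $j$ one can choose $\varrho$ and $T$ so that
\[
\Area(\Phi_0(P))\le dA+A/4\qquad\text{for all }P\in\mathcal P_d,\quad d\in\{k-1,k\}.
\]
\end{proposition}

\begin{proof}
Fix $j$ and $\varrho$ for now. We write $o(1)$ for quantities that tend to zero as $T\to\infty$, uniformly in $P$, and $C$ for constants depending only on $\gamma_0$ and $\ell$. Put $\tau(s)=\tanh(TP(s))$, so that $f_P=\beta\tau$. The set $\mathcal P_k$ is compact and each of its members has finitely many zeros. Therefore
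\begin{equation}\label{eq:sublevel}
\sup_{P\in\mathcal P_k}\big|\{s\in[s_-,s_+]:|P(s)|\le\kappa\}\big|\to0\qquad\text{as }\kappa\to0 .
\end{equation}

\medskip
\noindent\emph{Step 1: The tubes.}

We have $\sqrt{1-f_P^2}\le\sqrt{1-\beta^2}+\sqrt{1-\tau^2}$. By \eqref{eq:sublevel}, the last term has integral $o(1)$. The term $\sqrt{1-\beta^2}$ is at most $\sqrt{2r}$ on $[t_1-1,t_2+1]$. Elsewhere it vanishes, except in the Euclidean balls of radius $\varrho$ around the poles. By \eqref{eq:C0}, the first integral in \eqref{eq:area} is at most
\[
C\sqrt r+C\varrho^2+o(1).
\]

\medskip
\noindent\emph{Step 2: The sheets.}

We have $|f_P'|\le|\beta'|+\beta|\tau'|$. The term $|\beta'|$ contributes at most $Cr+C\varrho^2$ to the second integral in \eqref{eq:area}. For the other term, put
\[
G(s,\xi)=\beta(s)\,\rho(s,\beta(s)\xi),\qquad \mu=\max_s\int_{-1}^1G(s,\xi)\,d\xi .
\]
The function $G$ is continuous on $[s_-,s_+]\times[-1,1]$. If $P$ is constant there is nothing to estimate. Otherwise $[s_-,s_+]$ splits into at most $d$ intervals $I$ on which $P$ is strictly monotone. On each of them the substitution $\xi=\tau(s)$ gives
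\[
\int_I\beta|\tau'|\,\rho(s,\beta\tau)\,ds=\int_{\tau(I)}G(s(\xi),\xi)\,d\xi .
\]
Fix $\kappa>0$. For $|\xi|\le1-\kappa$, the point $s(\xi)$ lies in the interval $I\cap\{|P|\le T^{-1}\operatorname{artanh}(1-\kappa)\}$, whose length is $o(1)$ by \eqref{eq:sublevel}. By the uniform continuity of $G$, the integral is at most $\mu+2\kappa\max G+o(1)$. Since $\kappa$ is arbitrary, it is at most $\mu+o(1)$. Together with Step 1, this gives
\begin{equation}\label{eq:total}
\Area(\Phi_0(P))\le d\mu+C\sqrt r+C\varrho^2+o(1).
\end{equation}

\medskip
\noindent\emph{Step 3: The area of one sheet.}

The integral $\int_{-1}^1G(s,\xi)\,d\xi$ is the area of the zone $\{|y|\le\beta(s)\}$ in the slice at height $s$. For $s\in[t_1,t_2]$, this zone omits two caps, each of round area $2\pi r$. Its area is then at most
\[
a(t_*)-4\pi r/C_0=A .
\]
For $s\notin[t_1,t_2]$, by \eqref{eq:sign} the whole slice has area at most $\max\{a(t_1+1/j),a(t_2-1/j)\}$, which tends to $A$. So $\mu\le A+A/(16k)$ for large $j$, whatever $\varrho$ is.

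Finally, $r\to0$ as $\varepsilon\to0$. We take $\varepsilon$ so small that $C\sqrt r\le A/8$ in \eqref{eq:total}; this does not involve $k$. For each large $j$ we then take $\varrho$ small and $T$ large.
\end{proof}

\subsection{Lower bound}
For $(\Sigma,\Omega)\in\E$, let $v_\Omega(s)\in[0,1]$ be the fraction of the round area of $S^2$ occupied by $\{x:(x,s)\in\Omega\}$. For an interval $I$, put
\[
F_I(\Sigma,\Omega)=\int_I\big(v_\Omega(s)-\tfrac12\big)\,ds .
\]
This is a continuous function on $\E$. We use the round area, and not that of $g_j$, because it makes $F_I\circ\Phi_0$ exactly odd.

\begin{lemma}\label{lem:bisect}
There is $b>0$ such that the following holds for all large $j$. If $I\subset[-j,t_1-1]$ is an interval of length $b$ and $F_I(\Sigma,\Omega)=0$, then
\[
\Area\big(\Sigma\cap(S^2\times I)\big)\ge A-\frac{A}{4k}.
\]
\end{lemma}

\begin{proof}
We may assume that this area is at most $A$. Write $v=v_\Omega$. The coarea formula and the isoperimetric inequality on $S^2$ give
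\[
\int_I\sqrt{\min\{v,1-v\}}\,ds\le CA,
\]
where $C$ depends only on $\gamma_0$. Fix $\kappa\in(0,1/8)$ and put $b=4CA/\sqrt\kappa$. Then the set where $\kappa\le v\le1-\kappa$ has measure at most $b/4$.

There is $s'\in I$ with $v(s')<\kappa$, since otherwise the mean of $v$ over $I$ would be at least $\frac34(1-\kappa)>\frac12$. Likewise there is $s''\in I$ with $v(s'')>1-\kappa$. For all $x\in S^2$ outside a set of round area $8\pi\kappa$, we have $(x,s')\notin\Omega$ and $(x,s'')\in\Omega$. For these $x$ the segment $\{x\}\times I$ meets $\Sigma$. Thus the projection of $\Sigma\cap(S^2\times I)$ to $(S^2,\gamma_{t_1})$ has area at least $A-8\pi C_0\kappa$.

The Lipschitz constant of this projection tends to $1$ as $j\to\infty$, because $\hat\gamma_s\to\gamma_{t_1}$ uniformly for $s\in[-j,t_1-1]$. The lemma follows by choosing $\kappa$ with $8\pi C_0\kappa<A/(8k)$.
\end{proof}

\begin{proposition}\label{prop:width}
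For all large $j$, with $\varrho$ and $T$ as in Proposition \ref{prop:upper},
\[
\max_{P\in Z}\Area(\Phi_0(P))<kA-A/4\le\mathbf L(\Pi_k)\le kA+A/4 .
\]
\end{proposition}

\begin{proof}
The first and last inequalities follow from Proposition \ref{prop:upper}, since $(k-1)A+A/4<kA-A/4$.

For large $j$, the interval $[-j,t_1-1]$ contains $k$ disjoint intervals $I_1,\dots,I_k$ of length $b$. Put $F=(F_{I_1},\dots,F_{I_k}):\E\to\R^k$. By Lemma \ref{lem:bisect}, every zero of $F$ has area at least $kA-A/4$. In particular $F\circ\Phi_0$ does not vanish on $Z$.

We have $v_{\Omega_f}=(1+f)/2$ and $f_{-P}=-f_P$. So $F\circ\Phi_0$ restricts to an odd map from the $(k-1)$-sphere $Z$ to $\R^k\setminus\{0\}$. By the Borsuk--Ulam theorem this map has odd degree, and every continuous extension of it to the disk $X$ has a zero. Any $\Phi\in\Pi_k$ agrees with $\Phi_0$ on $Z$, so $F\circ\Phi$ has a zero in $X$. Hence $\max_X\Area(\Phi)\ge kA-A/4$.
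\end{proof}

\section{Existence of minimal spheres}\label{sec:existence}

In this section we combine the width estimates with the multiplicity one theorem to prove Theorem \ref{thm:B}, and then deduce Theorems \ref{thm:A} and \ref{thm:C}.

\subsection{Minimal spheres in a neck}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $\varepsilon_0$ so that Lemmas \ref{lem:cmc} and \ref{lem:stable} and Proposition \ref{prop:upper} apply, and so that $\eta\le A/4$. Fix $k\ge2$. Take $j$ so large that Proposition \ref{prop:width} holds, and that Proposition \ref{prop:frankel} holds with $\Lambda=(k+1)A$.

By Proposition \ref{prop:width}, Theorem \ref{thm:WZ} applies to $\Pi_k$ in $(S^3,g_j)$. The disjoint spheres it provides have area at most $\Lambda$, so there is only one of them by Proposition \ref{prop:frankel}(3). Call it $\Gamma_k$ and let $m$ be its multiplicity. Then
\begin{equation}\label{eq:m}
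|m\Area(\Gamma_k)-kA|\le A/4 .
\end{equation}
By Proposition \ref{prop:frankel}(1), $\Gamma_k$ is a minimal sphere for the original metric $g$ and lies strictly between $\Sigma_{t_1}$ and $\Sigma_{t_2}$. It remains to show that $m=1$ for the values of $k$ in the statement.

Suppose first that $\Sigma_*$ is unstable. Then $\Gamma_k$ is unstable by Proposition \ref{prop:frankel}(2), so $m=1$ for every $k\ge2$.

In general, Theorem \ref{thm:WZ} and Proposition \ref{prop:frankel}(2) show that $m>1$ is possible only if $\Gamma_k=\Sigma_*$. In that case \eqref{eq:m} says that $kA$ is within $A/4$ of $(A+\eta)\Z$. Since $kA=k(A+\eta)-k\eta$, so is $k\eta$. Now the interval $(A/4,\,3A/4+\eta)$ is longer than $\eta>0$, so $k\eta$ lies in it modulo $A+\eta$ for infinitely many $k$. For all these $k$ we have $m=1$.

Finally, use a fixed cutoff function to interpolate between $g$ and the product metric on $\{3\ell\le|z|\le4\ell\}$, and identify the two ends. After decreasing $\varepsilon_0$, this gives a metric of positive scalar curvature on $S^2\times S^1$ that equals $g$ near all the spheres $\Gamma_k$. Their areas tend to infinity, so their indices do too by Theorem \ref{thm:CKM}.
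\end{proof}

\subsection{Open sets of metrics}\label{ss:open}

\begin{definition}\label{def:U}
Let $M$ be a closed three-manifold. A metric $g$ on $M$ belongs to $\U$ if, for some $\gamma_0$ and $\ell$, there is an embedding $\iota:S^2\times[-4\ell,4\ell]\to M$ with the following two properties:
\begin{itemize}
\item $\iota^*g$ is an $\varepsilon_0(\gamma_0,\ell)$-neck;
\item its function $H$ has three consecutive simple zeros $t_1<t_*<t_2$ in $(-2\ell,2\ell)$, with $H'(t_*)<0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:closure}
If $(M,g)$ contains an isometric copy of some product $(S^2\times[-5\ell,5\ell],\gamma_0+dz^2)$, where $\gamma_0$ has positive curvature, then $g$ is a smooth limit of metrics in $\U$.
\end{lemma}

\begin{proof}
Replace the product by $\psi(z)^2\gamma_0+dz^2$, where $\psi=1+\kappa\cos(\pi z/\ell)$ on $[-4\ell,4\ell]$ and $\psi-1$ is cut off in a fixed way near $\pm5\ell$. For small $\kappa>0$ the leaves of Lemma \ref{lem:cmc} are the slices, and $H=2\psi'/\psi$. This function has consecutive simple zeros at $-\ell,0,\ell$, and $H'(0)<0$. Now let $\kappa\to0$.
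\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:cmc}, $H$ depends continuously in $C^1$ on the metric in $C^3$. So three consecutive simple zeros persist under small perturbations, and $\U$ is $C^3$-open. If $g\in\U$, then Theorem \ref{thm:B} applies to $\iota^*g$ and gives the required spheres. Here $a''(t_*)<0$, so $\Sigma_{t_*}$ is unstable and there is a sphere $\Gamma_k$ for every $k\ge2$.

To prove density, take any metric on $M$. After a $C^0$-small change it is Euclidean on a small ball, where it has the form $dR^2+R^2\gamma$ with $\gamma$ the round metric. Fix a radius $R_0$ inside this ball, and put $\ell=\lambda R_0$ with $\lambda$ small. Replace the factor $R$ by a function that equals $R_0$ for $|R-R_0|\le5\ell$ and equals $R$ for $|R-R_0|\ge6\ell$. This can be done with a change of order $\lambda$ in the $C^0$ norm. The new metric satisfies the hypothesis of Lemma \ref{lem:closure} with $\gamma_0=R_0^2\gamma$. Hence $\U$ is $C^0$-dense.

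If $M$ has a metric of positive scalar curvature, the construction of Gromov--Lawson \cite{GL80} modifies it inside a small ball so that it contains a segment of a round cylinder and still has positive scalar curvature. By Lemma \ref{lem:closure}, $\U$ contains metrics of positive scalar curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Lift the metric to $S^2\times\R$. By the uniqueness in Lemma \ref{lem:cmc}, the spheres $\Sigma_t$ form a periodic foliation. It descends to $S^2\times(\R/\ell\Z)$, and $a$ has period $\ell$. If $a$ has infinitely many critical points in one period, then infinitely many leaves are minimal spheres.

Otherwise, let $t_*\in[0,\ell]$ be a maximum point of $a$, and let $t_1<t_*<t_2$ be the neighboring critical points. Then $t_2-t_1\le\ell$, and the hypotheses of Theorem \ref{thm:B} hold. The open region between $\Sigma_{t_1}$ and $\Sigma_{t_2}$ embeds in the quotient. So the spheres $\Gamma_k$ descend to infinitely many embedded minimal spheres.
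\end{proof}

\begin{remark}\label{rem:sharp}
Consider a smooth convex hypersurface of revolution in $\R^4$ that contains a segment of a round cylinder. Its metric is a smooth limit of the metrics of strictly convex hypersurfaces, which have positive sectional curvature. By Lemma \ref{lem:closure} it is also a smooth limit of metrics in $\U$. Since bumpy metrics are dense \cite{Whi91}, there are bumpy metrics on $S^3$, as close as we like to positively curved ones, that admit embedded minimal two-spheres of unbounded Morse index.
\end{remark}

\end{document}
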